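# A 1.75+ε approximation for the Forest Augmentation Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Forest Augmentation Problem (FAP) asks for the fewest links, out of a given set, whose addition makes a given forest 2-edge-connected. Equivalently, it is the 2-Edge-Connected Subgraph problem with costs 0 and 1. Ratios far below 2 have long been known when the forest is a tree, but the best ratio known for FAP is 1.9955. We give a deterministic algorithm with ratio $7/4+\varepsilon$. The same algorithm has ratio $5/3+\varepsilon$ when the forest consists of paths, improving 1.9412, and ratio $3/2+\varepsilon$ when it is a matching, improving $13/8$. We first extend the leaf edge-cover bound and the token scheme of tree augmentation to forests. This yields a bridgeless graph with one spare token per component. We then join some components along cycles, so that the remaining ones form pieces small enough to be solved afresh by enumeration.

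## 1 Introduction

### 1.1 Problem definition and related problems

A multigraph is *2-edge-connected* (2EC) if it is connected and has no bridge. We consider the following problem.

> **Forest Augmentation Problem (FAP)**
> *Instance:* A 2EC multigraph $G=(V,F\cup E)$, where $F$ is a forest. The edges of $E$ are called *links*.
> *Objective:* Find a smallest $K\subseteq E$ such that $(V,F\cup K)$ is 2EC.

If $F$ is a spanning tree, this is the Tree Augmentation Problem (TAP). If $F$ is empty, it is the unweighted 2-Edge-Connected Subgraph problem. In the Path Augmentation Problem (PAP) the components of $F$ are paths, and in the Matching Augmentation Problem (MAP) $F$ is a matching.

### 1.2 Previous and related work

Ratio 2 for FAP follows from the algorithms for arbitrary costs [14, 16]. Much more is known in the two extreme cases. TAP admits ratio 1.393 [3], and a recent preprint claims $4/3$ [17]. For $F=\emptyset$, ratios below $5/4$ are known [13].

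Grandoni, Jabal Ameli and Traub [9] were the first to beat 2 for general forests, with ratio 1.9973. Hommelsheim [11] improved this slightly. For MAP the ratio went from $7/4$ [5] to $5/3$ [4] and then to $13/8$ [8], and weaker ratios hold relative to the cut LP [1, 2]. The recent result for bounded costs [12] requires positive costs, so it does not cover FAP.

| Problem | Best previous ratio | This paper |
|---|---|---|
| FAP | 1.9955 [11] | $7/4+\varepsilon$ |
| PAP | 1.9412 [11] | $5/3+\varepsilon$ |
| MAP | $13/8$ [8] | $3/2+\varepsilon$ |

Our starting point is the TAP algorithm of Kortsarz and Nutov [18], which builds on [6, 19]. It computes an edge cover of the leaves and converts the resulting lower bound into tokens. It then contracts subtrees that are closed with respect to their unmatched leaves, switching the matching in "dangerous" subtrees. We carry this scheme over to forests. Unlike [18], we compare with the integral optimum and do not bound an integrality gap.

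We also borrow the following ideas:

- the directed view of 2-edge-connectivity [9, 16];
- the trimming of directed hyperedges [7];
- the division into bridge covering and gluing, with paths that run through other components [5, 8];
- the contraction of long cycles [15], and the standard fact that DFS gives small separators in graphs without long cycles.

The replacement of two links by one in Section 6 resembles the rewiring of [10].

## 2 A leaf edge-cover bound for FAP

For an edge set $A$ and a vertex set $X$, let $A[X]$ be the set of edges of $A$ inside $X$, and let $d_A(X)$ be the number of edges of $A$ leaving $X$. Fix an optimal solution $O$ and write $\mathrm{opt}=|O|$. Let $0<\varepsilon\le1$ and $k=\lceil 33/\varepsilon\rceil$. We make three standard assumptions.

- *We have $\mathrm{opt}\ge k$.* Otherwise enumeration solves the instance.
- *A link may be bought several times.* If deleting a repeated copy creates a bridge, replace that copy by another link of $G$ across the same cut.
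- *$F$ has no isolated vertex.* Replace an isolated vertex $v$ by an $F$-edge $v'v''$, and make each link of $v$ available at both ends. Solutions map back by contraction. The optimum does not increase, since every component of $(F\cup O)-v$ has at least two links to $v$, and we can attach one to each end. PAP and MAP instances keep their type.

Let $L$ be the set of leaves of $F$. Summing degrees over a component of $F[X]$ gives
$$|X\cap L|\ \ge\ 2-d_F(X)\qquad\text{for all }\emptyset\ne X\subseteq V. \tag{1}$$

**Definition 1 (twin link).** A link $bb'$ between leaves is a *twin link* if some $X$ has $d_F(X)\le1$ and $X\cap L=\{b,b'\}$.

For such an $X$, the forest $F[X]$ is connected by (1), and every branch off the $b$–$b'$ path leaves $X$. So $bb'$ is a twin link exactly when $F$ has a $b$–$b'$ path $P$ with $d_F(P)\le1$.

The algorithm computes a maximum matching $M$ among the non-twin links between leaves.

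**Definition 2 (item, slot, ticket, tokens).** An *item* is a link of $M$ or a leaf unmatched by $M$. A *slot* is an end of a link of $O$. At each leaf choose one *primary* slot, if possible on a link that leaves the leaf's component of $F$. All other slots are *tickets*. Every slot and every item carries half a token. For $X\subseteq V$ put
$$t(X)=\tfrac12\big(\#\text{slots in }X+\#\text{items contained in }X\big),\qquad t^+(X)=t(X)+\tfrac12 d_M(X).$$

Slots and tokens are used only in the analysis. Let $(\rho,\theta)$ be $(\frac74,\frac14)$ for FAP, $(\frac53,0)$ for PAP, and $(\frac32,0)$ for MAP.

**Lemma 1.** $t(V)+\theta|M|\le\rho\cdot\mathrm{opt}$.

*Proof.* Among the links of $O$ with two primary slots, let $T$ be the number of twin links and $n_2$ the number of other links. Let $n_1$ and $n_0$ count the links with one and with no primary slot. Then
$$\mathrm{opt}=n_2+T+n_1+n_0,\qquad |L|=2n_2+2T+n_1,\qquad |M|\ge n_2.$$
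Since $t(V)=\mathrm{opt}+\frac12(|L|-|M|)$, we get
$$t(V)+\theta|M|\le \mathrm{opt}+(\tfrac12+\theta)n_2+T+\tfrac12n_1. \tag{2}$$

The $F$-paths of the $T$ twin links are disjoint, because at most one $F$-edge leaves each. None of them spans $V$, as $\mathrm{opt}>1$. At least $2-d_F(P)$ links of $O$ leave such a path $P$, and their slots in $P$ are tickets. There are $n_1+2n_0$ tickets in total.

For FAP this gives $T\le\frac34T+\frac14(n_1+2n_0)$. For PAP we have $d_F(P)=0$, so $T\le\frac23T+\frac16(n_1+2n_0)$. For MAP, the choice of primary slots gives $T=0$. Substituting into (2) proves the three bounds. ∎

**Theorem 1.** For every fixed $\varepsilon>0$, FAP admits a deterministic polynomial time algorithm that computes a solution of size at most $t(V)+\theta|M|+\varepsilon\cdot\mathrm{opt}$. Its ratio is therefore $\frac74+\varepsilon$ for FAP, $\frac53+\varepsilon$ for PAP, and $\frac32+\varepsilon$ for MAP.

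The exponent of the running time is $O(1/\varepsilon^2)$.

## 3 Proof of Theorem 1

### 3.1 Reduction to two lemmas

The first lemma removes all bridges and leaves one token in each component. A component may borrow the half token of a *special* link of $M$.

**Lemma 2.** One can compute in polynomial time a partition of $V$ into *parts* $C$ with $d_F(C)=0$, and link multisets $K(C)$ such that each $(C,F[C]\cup K(C))$ is 2EC. Moreover, there exist *special links* $b_1b_1',b_2b_2',\ldots\in M$ and sets $W_1,W_2,\ldots$ with the following properties.

1. Every part satisfies $|K(C)|+1\le t(C)+\frac12|\{j:b_j'\in C\}|$, except that one part may violate this by at most 1.
2. $W_j$ is a union of parts that contains $b_j$ but not $b'_j$, and $G[W_j]$ is connected. Every link leaving $W_j$ ends in the part of $b_j'$.
3. At most $t(W_j)$ links of $O$ have an end in $W_j$.
4. If $j<j'$, then $b_{j'}b'_{j'}$ has no end in $W_j$.

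The second lemma says that the tokens of any set suffice to attach it to the rest of the graph. Let $G_U$ denote $G$ with $V\setminus U$ contracted to one node.

**Lemma 3.** For every $U\subsetneq V$, the instance $G_U$ has a solution of size at most $t^+(U)+\theta|M[U]|$.

Lemma 2 is proved in Sections 4 and 5, and Lemma 3 in Section 6.

### 3.2 The algorithm

Let $\Gamma$ be $G$ with every part contracted. Give a part $C$ the weight $w(C)=|K(C)|+1$. No part contains a special link, so the total weight is $N\le t(V)+1\le3\,\mathrm{opt}$.

> **Algorithm 1: Forest-Cover**
>
> 1. Compute $M$ and the parts of Lemma 2.
> 2. Find a maximal family of disjoint cycles of $\Gamma$ with at least $k$ nodes each. Buy their links and contract each cycle to a *hub*.
> 3. Take a DFS forest of the graph induced by the other parts. While some rooted subtree has weight at least $k^2$, choose a minimal one, with root $v$. Declare $v$ and its $k-1$ nearest ancestors (as far as they exist) to be hubs, and delete the subtree from the forest. If there is no hub at the end, declare any part a hub.
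> 4. While the current contraction of $\Gamma$ has a cycle through at least two hubs, buy its links and contract it to a hub. A link taken twice counts as a cycle.
> 5. Buy $K(C)$ for every part $C$ inside a hub. These parts are *absorbed*.
> 6. The components left after deleting the hubs are the *pieces*. For each piece $P$, solve the instance $G^P$ formed by the vertices in $P$ and the $h(P)$ adjacent hubs, as described below.

Step 2 takes polynomial time: try each path on $k$ nodes and test whether it extends to a cycle.

Steps 2 and 3 create $q\le N/k+1$ hubs. In Step 3 there is no cycle on $k$ or more nodes, so every edge from the chosen subtree to a proper ancestor of $v$ ends at a hub. Hence each piece lies in a child subtree of some chosen $v$, or in a tree that remains at the end. Thus $w(P)<k^2$.

A cycle in Step 4 with $j\ge2$ hubs and $p$ other nodes has $p+j\le p+2(j-1)$ links. So Steps 2 and 4 buy at most $2q$ cycles, whose total length is at most the number of absorbed parts plus $2q$.

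After Step 4 no two hubs are adjacent, and the incidence graph of hubs and pieces is a tree. So each $G^P$ is a contraction of $G$, and $O$ induces a solution of it. Any solutions of the instances $G^P$, together with the links already bought, form a solution of $G$.

**Solving a piece.** Write $h=h(P)$. Take the sets $K(C)$ of the parts in $P$, and a doubled spanning tree on these parts and the $h$ hubs. This is a solution of size at most $2w(P)+2(h-1)$. If $h>k^2$ we use it, and its size is at most $4(h-1)$. Otherwise its size is at most $4k^2$, and we find an optimal solution by enumeration. In both cases
$$\mathrm{cost}(P)\le t^+(P)+\theta|M[P]|+4(h-1). \tag{3}$$

To prove (3) in the second case, grow a 2EC subgraph $D$ of $F\cup O$ in $G^P$, starting from one hub. While some hub is outside $D$, add two edge-disjoint paths from it to $D$. Such a step puts at most four link ends on each newly included hub, and at most two on the old $D$. So at most $6(h-1)$ link ends of $D$ lie at hubs. All its other link ends are slots in $R=P\cap V(D)$, so $D$ has at most $t(R)+3(h-1)$ links. Complete $D$ by applying Lemma 3 to $P\setminus R$. Since $t(R)+t^+(P\setminus R)\le t^+(P)$, inequality (3) follows.

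**The total cost.** Sum Lemma 2(1) over the absorbed parts and (3) over the pieces. By the tree structure, $\sum_P(h(P)-1)\le q$. Every slot and item is counted at most once, with one exception: a special link is counted twice if $b_j'$ is in an absorbed part and $b_j$ is in a piece $P$.

In that situation $P\subseteq W_j$, so by Lemma 2(4) each piece has at most one such index $j$. There are three cases.

- *$P=W_j$.* Then $h(P)=1$ and $P$ is solved optimally. By Lemma 2(3), $\mathrm{cost}(P)\le t(P)\le t^+(P)-\frac12$, so nothing is lost.
- *$h(P)\ge2$.* There are at most $q$ such pieces.
- *$h(P)=1$ and $P\ne W_j$.* Since $G[W_j]$ is connected, the hub containing $b'_j$ also contains a part in $W_j$. So some bought cycle has a link leaving $W_j$. All links leaving $W_j$ lie in one biconnected component of $\Gamma$, and each link of that component has an end in $W_j$. By Lemma 2(4), these components differ for different $j$. The links of a cycle in a contraction of $\Gamma$ lie in a single biconnected component of $\Gamma$. Hence this case occurs at most $2q$ times.

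The solution therefore exceeds $t(V)+\theta|M|$ by at most
$$1+2q+4q+\tfrac32q\ \le\ 8q+1\ \le\ 24\,\mathrm{opt}/k+9\ \le\ \varepsilon\cdot\mathrm{opt}.$$
This proves Theorem 1, given Lemmas 2 and 3.

## 4 Proof of Lemma 2

### 4.1 Invariants

The algorithm works in rounds. Each round contracts at least two nodes into a *compound* node. Uncontracted vertices are *original* nodes. We identify a node with its vertex set.

A link of $M$ is *live* if both its ends are original, and is a *tie* if exactly one end is original.

**Structure Invariant.** Every compound node $X$ contains an item and has a link multiset $K(X)$ such that $(X,F[X]\cup K(X))$ is 2EC. The total number of $F$-edges and ties leaving $X$ is at most one.

**Tokens Invariant.** Every compound node $X$ satisfies $|K(X)|+1\le t(X)+\frac12|\{j:b'_j\in X\}|$. The node created last may violate this by at most 1.

There are three kinds of nodes:

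- A *pin* is an original leaf unmatched by $M$, or a compound node incident to an $F$-edge or a tie.
- The other compound nodes are *free*.
- The other original nodes are *plain*.

The algorithm stops when all nodes are free. They are the parts.

Every pin, free node, live link and tie owns a *coin* worth one token. A compound node has its coin by the Tokens Invariant. The coin of an unmatched leaf consists of its item and its primary slot. The coin of a tie consists of its item and the primary slot at its original end. The coin of a live link consists of the primary slots at its ends, so its item is still unused.

### 4.2 Closed sets

The objects defined here exist only within one round.

A round starts by choosing a maximal family of node-disjoint *greedy paths*. These are paths of links that join two pins and whose inner nodes, if any, are free. If a pin $y$ is on no greedy path, its *zone* $Z(y)$ consists of $y$ and all nodes reachable from $y$ by links using only free nodes off the greedy paths.

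The round also builds disjoint *clusters*, of which initially there are none. A cluster $B$ is a node set with the following properties.

- $B$ contains exactly one pin $x$ and exactly one live link $cc'$. It meets no greedy path at the time it is formed.
- Exactly one $F$-edge leaves $B$, at a plain node $s$. No live link or tie leaves $B$, and the end in $B$ of every link leaving $B$ is plain.

In particular, $Z(x)\subseteq B$.

**Definition 3 (switch).** A *switch* of such a set $B$ is a node $v$, the *exit*, together with a graph $D'$ such that $D'$ plus an extra edge $vs$ is 2EC. The graph $D'$ consists of the plain nodes of $B$, the edges $F[B]$, and one of the following, where the names $c,c'$ may be exchanged.

- (a) A path of links from $x$ through $Z(x)$ to $c'$, and the tie at $x$ if there is one. Here $v=c$.
- (b) Links $xc$ and $xc'$. Here $x$ has a tie, $v$ is its original end, and $Z(x)=\{x\}$.
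- (c) The link $cc'$. Here $x$ has a tie, $v$ is its original end, and $Z(x)\neq\{x\}$. In this case $x$ is not in $D'$, and we say that $x$ is *dropped*.

The existence of a switch with a given exit is easy to test, since the choice of the path in (a) does not matter.

In (a), the path is paid by the coins of $x$ and its inner nodes, and the tie pays for itself. The coin of $cc'$ remains. In (b), the coins of $x$ and $cc'$ pay, and in (c), the coin of $cc'$ pays. In these two cases the coin of the tie remains. We call the remaining coin the *coin of the cluster*.

Each cluster is stored with a switch whose exit has a link leaving the cluster. It is also stored with an *inner graph*, namely the graph $D$ of Lemma 4 computed when the cluster was formed.

A free node is *available* if it is in no cluster and on no greedy path. Whenever a cluster is formed, we add further disjoint greedy paths for as long as possible. Each of these joins the exits of two clusters through available nodes.

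Now define an auxiliary graph $H$. Its nodes are the clusters and the unavailable nodes outside clusters, where pins and plain nodes count as unavailable. Its edges are the $F$-edges, live links, ties and greedy path links between them. Every node of $H$ that is a pin or a cluster and is on no greedy path has a *port*, with a set $N(\cdot)$ of *tails*:

- For a pin $y$, the tails are the other nodes of $H$ that have a link to $Z(y)$.
- For a cluster $B$ with exit $v$, let its *zone* $Z(B)$ consist of the nodes reachable from $v$ using only available nodes outside the zones of pins, excluding $v$ itself. The tails are the other nodes of $H$ that have a link to $Z(B)\cup\{v\}$, and the pins of $H$ whose zone has a link to $v$.

A port at $y\in S$ is *open* in $S$ if $N(y)\not\subseteq S$. Let $\varphi(S)$ be $d_H(S)$ plus the number of ports open in $S$.

**Definition 4 (closed set, root, rich set).** A nonempty node set $S$ of $H$ is *closed* if $\varphi(S)\le1$. Its *root* is the node of $S$ carrying the leaving edge or open port, or any node of $S$ if $\varphi(S)=0$. The set $\bar S$ is obtained from $S$ by expanding its clusters and adding the zones of its non-open ports. We call $S$ *rich* if its root is a pin or a free node, or if it contains a whole greedy path between two pins.

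The set of all nodes of $H$ is closed. An inclusion-minimal closed set can be found in polynomial time. Indeed, view edges as pairs of opposite arcs, and a port as arcs from its tails to its owner. After deleting at most one edge or port, a minimal closed set is a strong component with no entering arc.

**Lemma 4.** For a minimal closed set $S$, one can compute in polynomial time a 2EC graph $D$, made of $F$-edges and links, with the following properties.

1. $D$ contains all non-free nodes of $\bar S$ except dropped pins, and its other nodes are free. If $S$ has no open port, then $V(D)\subseteq\bar S$.
2. The links of $D$ are paid by distinct coins, each owned by a node of $D$ or by a live link or tie inside $\bar S$.
3. If $S$ is rich, one such coin is left over.

*Proof.* Let $r$ be the root. By minimality, $\varphi(X)\ge2$ for every nonempty $X\subseteq S-r$. All edges at such an $X$, and all tails of its ports, lie in $S$.

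*Trimming.* We reduce the ports in $S-r$, one at a time, to a single tail while keeping these inequalities. Fix a port at $y$. Consider the sets $X\subseteq S-r$ with $\varphi(X)=2$ in which it is open. The function $\varphi$ is a sum of submodular functions, one for each edge and port. For two such sets $X,Y$, both $X\cap Y$ and $X\cup Y$ have value at least 2, so every summand satisfies submodularity with equality. Hence $X\cup Y$ is also such a set. Keep a tail outside the union of all these sets. The port becomes an arc, and the inequalities still hold.

*Expanding clusters.* Replace the non-root clusters, one at a time, by their switch graphs. A cluster is entered only by its $F$-edge, at $s$, and by one arc or greedy link, at $v$. Suppose that $X$ avoids $r$ and splits $D'$. If $X$ does not separate $s$ from $v$, then two edges of $D'$ enter $X$. Otherwise at least one edge of $D'$ enters $X$. In addition, at least two edges or arcs enter $X\cup V(D')$, and at most one of them enters outside $X$. So every nonempty set avoiding $r$ is still entered twice.

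*Realizing arcs.* Replace the arc into a pin $y$ by a path of links $P_y$ through $Z(y)$. Replace the arc into a cluster by a path to its exit through its zone, if possible. If this is not possible, the tail is a pin $y$ whose zone has a link to the exit $v$. Then follow a path from $v$ through $Z(y)$ towards $y$, and stop at the first node of $P_y$. Here $P_y=\{y\}$ if $y=r$.

By the maximality of the greedy paths, each link-connected component of available nodes is adjacent to at most one pin with a port, and to at most one exit with a port. So the new paths have disjoint interiors, and at most one of them ends at an inner node of a given $P_y$. When this happens, the two paths form a connected graph replacing an arc out of $y$ and an arc into $y$. At most one of these two arcs enters any given set, and then the connected graph crosses that cut. A set consisting only of new inner nodes is crossed twice by a path through it. Hence the resulting undirected graph is 2EC. If $r$ is a cluster, replace it by its inner graph. That graph is 2EC and contains all plain nodes of the cluster, so the result $D$ is 2EC.

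*Payment.* Live links and ties outside clusters pay for themselves. Switch graphs are paid as described above, and an inner graph is paid by induction. The path of a port is paid by the port's owner and the path's inner nodes.

A greedy path that meets $S$ either lies in $S$, or meets it in a subpath containing $r$. Each node of this subpath owns a coin, and it has one more node than links. So we can pay for it without the coin of $r$, and a whole path between two pins leaves a coin over. If $r$ is a pin or a free node, its coin is never used. ∎

### 4.3 The rounds

**Definition 5 (dangerous set).** A minimal closed set $S$ is *dangerous* if it is not rich, an $F$-edge leaves it, $\bar S$ contains exactly one pin and one live link, and $\bar S$ has a switch whose exit has a link leaving $\bar S$.

Under the conditions preceding the switch, $S$ has no open port and meets no greedy path. So $\bar S$ has the properties required of a cluster, and its switches are defined.

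> **Algorithm 2: One round**
>
> 1. Choose the greedy paths between pins.
> 2. Find a minimal closed set $S$ and its graph $D$ from Lemma 4.
> 3. If $S$ is dangerous, make $\bar S$ a cluster with inner graph $D$, replacing any cluster inside it. Add greedy paths between exits, and return to Step 2.
> 4. Otherwise contract $V(D)$ to a compound node $R$. Let $K(R)$ consist of the links of $D$ and the sets $K(X)$ of its compound nodes. Discard all clusters and greedy paths.

**Termination.** A new cluster contains at most one old cluster. It contains it properly, because the old exit has a link leaving the old cluster. So Step 3 occurs at most $|V|$ times in a round.

A single node of $H$ other than a cluster is never closed. Either it has two edges in $H$, or it is a pin with one edge and a port, and some link leaves its zone. So Step 4 contracts at least two nodes, and the algorithm is polynomial.

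**The Structure Invariant.** Every $F$-edge or tie leaving $R$ was an edge of $H$ leaving $S$, so there is at most one. If $D$ contains a compound node, a pin, or both ends of a live link, then $R$ contains an item. Otherwise $D$ consists of plain nodes, and each of its leaves is the end of a live link or tie leaving $S$. Then $|R\cap L|+d_F(R)\le1$, contradicting (1).

**Dropped pins.** Consider a pin $x$ dropped from the contracted graph $D$. Let $bb'$ be its tie, with $b\in x$, and put $W=Z(x)$. The coin of the tie may have been spent, but its item is not contained in $R$. So half a token is missing.

All links leaving $W$ end at plain nodes of the cluster, and these nodes carry only three primary slots. If $d_O(W)\ge4$, one of the $O$-links leaving $W$ ends at a ticket. We *set aside* this ticket to replace the missing half token. If $d_O(W)\le3$, we declare $bb'$ special, with the set $W$.

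We now check properties (2)–(4) of Lemma 2 for a special link. After the contraction, $W$ is a link-connected set of free nodes whose only neighbor is $R$. A path with both ends outside $W$ cannot enter $W$. So the nodes of $W$ are never contracted again, which gives (2) and (4).

Since the switch has type (c), $W$ contains a node $z\ne x$. Each of $x$ and $z$ contains an item. As $d_F(z)=0$, inequality (1) and the absence of twin links in $M$ show that $z$ meets a further item. That item is contained in $W$, because $bb'$ is the only link of $M$ leaving $W$. Thus
$$t(W)\ge |O[W]|+\tfrac12d_O(W)+\tfrac32\ge|O[W]|+d_O(W),$$
which gives (3).

**The Tokens Invariant.** For the set $S$ in Step 4, use the following notation:

- $m$ is the number of live links inside $\bar S$.
- $\tau$ is the number of tickets at plain nodes of $\bar S$ that were not set aside.
- $\beta=1$ if a live link or tie leaves $S$ at a plain node, and $\beta=0$ otherwise.

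The $m$ items, the $\tau$ tickets, and the primary slot at the root when $\beta=1$ are all counted in $t(R)$. None of them belongs to a coin of Lemma 4(2). The links of $D$ are already paid, so we need just one more token for the coin of $R$. If $S$ is rich, Lemma 4(3) provides it. If $\bar S$ contains all nodes, this is the last round. The remaining case is covered by the next statement.

**Lemma 5.** If $S$ is neither rich nor dangerous, and $\bar S$ does not contain all nodes, then $m+\tau+\beta\ge2$.

This proves Lemma 2, given Lemma 5.

## 5 Proof of Lemma 5

Suppose that $S$ is not rich, that $\bar S$ omits some node, and that $m+\tau+\beta\le1$. We show that $S$ is dangerous.

Since $m\le1$, $S$ contains at most one cluster. As $S$ is not rich, no pin or free node of $\bar S$ lies on a greedy path, and no pin has an open port. Hence the zones of the pins of $\bar S$ lie in $\bar S$. By the maximality of the greedy paths, they are disjoint and pairwise non-adjacent. We obtain two facts:

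- Every link leaving the zone of a pin of $\bar S$ ends at a plain node of $\bar S$.
- The end in $\bar S$ of every link leaving $\bar S$ is plain.

Let $p$ be the number of pins in $\bar S$, and let $p'$ of them have ties. These ties lie inside $\bar S$, because the root is not a pin.

Not counting the tickets set aside, the plain nodes of $\bar S$ carry $2m+p'+\beta+\tau$ slots. At least one $O$-link leaves the zone of each pin, and at least two leave it if the pin has a tie. If a ticket was set aside for the zone, at least three other $O$-links leave it. Also, at least $2-d_F(\bar S)$ links of $O$ leave $\bar S$. All these links use different slots, so
$$2m+\tau+\beta\ \ge\ p+2-d_F(\bar S), \tag{4}$$
and the inequality is strict if a ticket was set aside.

Suppose that $p=0$. Then $\bar S$ consists of plain nodes and has $2m+\beta$ leaves. If $\beta=1$, then $m=0$ and $d_F(\bar S)=0$, contradicting (1). If $\beta=0$, then (1) gives $m=1$, and the live link is a twin link. This contradicts the choice of $M$.

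So $p\ge1$. The left side of (4) is at most 2 and the right side is at least 2. Hence
$$m=p=d_F(\bar S)=1,\qquad \tau=\beta=0,$$
and no ticket was set aside. Let $x$ be the pin, $cc'$ the live link, and $s$ the end in $\bar S$ of the leaving $F$-edge.

By equality in (4), exactly one $O$-link leaves $\bar S$. It uses the primary slot of a leaf $v$. Every other slot at a plain node of $\bar S$ belongs to an $O$-link from $Z(x)$. The free nodes of $\bar S\setminus Z(x)$ therefore form a set that no edge of $F\cup O$ leaves, so there are none.

In $F\cup O$, contract $Z(x)$ into $x$. Also contract the complement of $\bar S$. This gives a node of degree 2, which we replace by an edge $vs$. The resulting graph $Q$ is 2EC.

If $x$ has no tie, we may name the leaves so that $v=c$. Then $Q=F[\bar S]+xc'+cs$, and we have a switch of type (a).

If $x$ has a tie with original end $b'$, then $x$ has degree 2 in $Q$. Its neighbors are the two nodes of $\{b',c,c'\}\setminus\{v\}$. If $v\in\{c,c'\}$, we again have a switch of type (a), in which the tie serves as the edge $xb'$. If $v=b'$ and $Z(x)=\{x\}$, we have a switch of type (b). Otherwise, replacing the path $c,x,c'$ by the link $cc'$ gives a switch of type (c).

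In every case the exit $v$ has a link leaving $\bar S$. So $S$ is dangerous. ∎

## 6 Proof of Lemma 3

Let $r$ be the contracted node of $G_U$. A *root link* is a link of $O$ at $r$. A leaf of $U$ whose partner in $M$ lies outside $U$ is regarded as unmatched. A link in both $M$ and $O$ is regarded as two parallel links.

### 6.1 Arbitrary forests

Subdivide every $F$-edge at $r$ by a new unmatched leaf, which joins $U$, and regard the half incident to $r$ as a root link. This raises the claimed bound by 1. The solutions constructed below use that root link exactly once, and undoing the subdivision removes its cost. No twin links are created. So we may assume that no $F$-edge is incident to $r$.

Let $i=|O[U]|$ and $d=d_O(U)$, and let $\kappa$ be the number of items in $U$. Then
$$t^+(U)=i+\tfrac12(d+\kappa).$$

For $A\subseteq M[U]$, let $J_A$ be the graph $(U,F[U]\cup O[U]\cup A)$. Its *blocks* are its 2EC components, including single vertices. A block $B$ has *demand* $\max\{0,2-d_{J_A}(B)\}$. Let $\ell(A)$ be the total demand.

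Since $O$ is feasible, every block has at least as many root links as its demand. Adding that many at each block makes $J_A$, together with $r$, 2EC. Hence $\ell(\emptyset)\le d$, and every $A$ gives a solution of size
$$i+|A|+\ell(A). \tag{5}$$

Start with $A=\emptyset$. By (1), we can choose in each block as many distinct leaves as its demand. Call them *representatives*. A link of $M[U]$ is *double* if both its ends are representatives.

A double link $e$ is *blocked* if its ends are in the same component of $J_A$, and the union $X_e$ of the blocks on the path between them has $d_{J_A}(X_e)\le1$. Such an $X_e$ contains no other representative. The sets $X_e$ of distinct blocked links are disjoint, since a path with both ends outside $X_e$ cannot enter it.

If a double link is not blocked, adding it to $A$ lowers $\ell$ by 2. The remaining representatives then match the new demands. This gives our first rule.

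**Rule 1.** Add an unblocked double link to $A$. Its ends cease to be representatives.

Apply Rule 1 exhaustively. Then $\ell(A)\le d-2|A|$. Let $\delta$ be the number of remaining double links, all of which are blocked. Counting representatives item by item gives $\ell(A)\le\kappa+\delta$.

Since $M$ has no twin links, each $X_e$ contains a third leaf, which is not a representative. There are $\kappa+|M[U]|$ leaves, so $\ell(A)\le\kappa+|M[U]|-\delta$. Averaging the last two bounds gives $\ell(A)\le\kappa+\frac12|M[U]|$. Therefore (5) is at most
$$i+\tfrac12d+\tfrac12\ell(A)\ \le\ t^+(U)+\tfrac14|M[U]|.$$
This proves Lemma 3 for $\theta=\frac14$.

### 6.2 Forests of paths

Now let $F$ consist of paths. We prove the bound $t^+(U)$ by induction on $|U|$, before making any subdivision. The case $U=\emptyset$ is trivial.

Call a nonempty $R\subseteq U$ *reducible* if some 2EC graph on $R\cup\{r\}$ consists of $F$-edges and at most $t(R)$ links. If such a set exists, we are done by induction, since $t(R)+t^+(U\setminus R)\le t^+(U)$. So assume that none exists.

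A *ring* is a cycle of $F\cup M$ inside $U$. No edge of $F\cup M$ leaves a ring. A ring $C$ has $m_C\ge2$ links of $M$, since $M$ has no twin links. If it has $\tau_C$ tickets, then
$$t(C)=m_C+\tfrac12(m_C+\tau_C).$$

**Lemma 6.** If no set is reducible, the following hold.

1. No $M$-link of a ring has root links at both its ends.
2. Every ring satisfies $m_C+\tau_C\le3$.
3. If two distinct rings $C_1,C_2$ have tickets, then no vertex of $C_1$ with a root link is joined to $C_2$ by a path of $F\cup O$ inside $U$.

*Proof.* (1) Otherwise, replace that link of the ring by the two root links. This uses $m_C+1\le t(C)$ links.

(2) Take $C$ together with two edge-disjoint paths of $F\cup O$ from $r$ to $C$, each stopped at its first vertex in $C$. Charge $\frac12$ to each end of each link on the paths. Ends outside $C\cup\{r\}$ are paid by their slots. The ends at $r$ cost at most 1 in total, and the ends in $C$ cost 1. So the vertex set of this graph, without $r$, is reducible if $t(C)\ge m_C+2$. This holds when $m_C+\tau_C\ge4$.

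(3) By (2), each of the two rings has two $M$-links, one ticket, and $\frac72$ tokens. Suppose that such a root link and path exist. They form a unit flow from $r$ to $C_2$. One augmentation gives two edge-disjoint paths of $F\cup O$ from $r$ to $C_2$, one of which starts with the given root link. Take these paths and $C_2$, and charge as in (2). We are short of at most half a token.

The paths use a positive even number of slots of $C_1$. If they use two, add the ring $C_1$. It is charged $2+1$ and has $\frac72$ tokens. If they use at least four, they visit three leaves of $C_1$, and so both ends of one of its $M$-links. That item supplies the half token. In both cases we obtain a reducible set. ∎

Now make the subdivisions of Section 6.1, which do not affect rings, and choose representatives for $A=\emptyset$. For a blocked link $e$, call a leaf of $X_e$ *spare* if it is neither an end of $e$ nor covered by $A$. Apply Rule 1 and the following two rules exhaustively. In each rule, the ends of the added links cease to be representatives.

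**Rule 2.** If $e$ is blocked, $d_{J_A}(X_e)=1$, and $X_e$ has a spare leaf $u$, add $e$ to $A$ and make $u$ a representative.

**Rule 3.** Suppose that $e$ is blocked, $d_{J_A}(X_e)=0$, and $X_e$ has distinct spare leaves $u,u'$ such that $uv\in M$ for a representative $v$. Add $e$ and $uv$ to $A$ and make $u'$ a representative.

In Rule 3 we have $v\notin X_e$. After either rule, $X_e$ is a block of demand 1, so the representatives still match the demands. No representative is ever covered by $A$. Each rule lowers $\ell$ by at least the number of links it adds. Thus at the end
$$|A|+\ell(A)\le d. \tag{6}$$

**Lemma 7.** At the end, no set $X_e$ is a union of rings.

*Proof.* Suppose that $X_e$ is a union of rings. Among its $M$-links, choose one that was double at the earliest time. Its ends were both initial representatives. Indeed, a leaf promoted by Rule 2 or 3 shares a block with a link that was double earlier, and $X_e$ is a union of blocks.

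Let $B\subseteq X_e$ be the block of $J_\emptyset$ containing one of these ends. It has positive demand, so it has a root link. Suppose that $|B|>1$. Then every vertex of $B$ has degree at least 2 inside $B$, and at least two edges of $F\cup O$ leave $B$. A vertex $v$ carries $d_{F\cup O}(v)-2$ tickets. So $B$ has two tickets, one of them at a vertex with a root link. If they lie on one ring, this contradicts Lemma 6(2). Otherwise it contradicts Lemma 6(3).

So each end of the chosen link is a block by itself and has a root link. This contradicts Lemma 6(1). ∎

We can now finish the proof of Lemma 3. Since $F$ consists of paths, $|X\cap L|\equiv d_F(X)\pmod 2$ for every $X$. Let $e$ be a remaining double link. It is blocked, as Rule 1 does not apply.

Suppose that exactly one edge $f$ of $J_A$ leaves $X_e$. By Rule 2, $X_e$ has no spare leaf. If $f\in F$, all leaves of $X_e$ are paired inside it while $d_F(X_e)=1$. If $f\in A$, all but one are paired inside it while $d_F(X_e)=0$. Both cases violate parity. So $f\in O$, and $X_e$ is a union of rings, contradicting Lemma 7.

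Hence no edge of $J_A$ leaves $X_e$. The number of its spare leaves is even by parity, and nonzero by Lemma 7. Since Rule 3 does not apply, each spare leaf belongs to an item outside $A$ that has no representative.

The sets $X_e$ are disjoint, and an item has at most two leaves. So, among the $\kappa-|A|$ items outside $A$, at least as many have no representative as have two. It follows that $\ell(A)\le\kappa-|A|$. Together with (6), this bounds the solution size (5) by
$$i+\tfrac12(d+\kappa)=t^+(U).$$
This completes the proof of Lemma 3, and with it the proof of Theorem 1. ∎
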